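\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\lh}{\hat{\ell}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\CHh}{\widehat{CH}}
\newcommand{\dg}{\mathop{\widehat{\mathrm{deg}}}}
\newcommand{\chh}{\mathop{\widehat{\mathrm{ch}}}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\cas}{\mathsf{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gd}{\mathfrak{g}^{\vee}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\bi}{\mathfrak{b}}
\newcommand{\pd}{\partial}
\newcommand{\pb}{\bar{\partial}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
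\DeclareMathOperator{\curv}{curv}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Racah duality and the arithmetic standard conjectures]
{Racah duality and the arithmetic standard conjectures for Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arithmetic hard Lefschetz and Hodge index conjectures of Gillet
and Soul\'e for every Grassmannian $G(r,N)$ over $\Z$ with its Pl\"ucker
metric. The case $r=2$ is due to Kresch and Tamvakis. Both conjectures reduce
to the positivity of an operator $\Theta$ on primitive cohomology. We express
$\Theta$ through Racah polynomials in noncommuting operators, and the duality
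between the degree and the variable turns this expression into a sum of
squares. The result extends to all compact Hermitian symmetric spaces. We also
show that the invariant metric is the least favorable among the positive
metrics of a given height. This proves the conjectures for every positive
metric whose height exceeds a sharp threshold, and for every arithmetically
ample line bundle on a product of projective spaces and quadrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{se1}

On a complex projective manifold of dimension $d$, multiplication by an ample
class $\ell$ has two basic properties. The map
$\ell^{d-2p}:H^{p,p}\to H^{d-p,d-p}$ is bijective, and the form
$(-1)^p\int x^2\ell^{d-2p}$ is positive definite on the real $(p,p)$-classes
killed by $\ell^{d-2p+1}$. Gillet and Soul\'e \cite{GS3} proposed analogues of
these facts in Arakelov theory. Let $X$ be a regular scheme, projective and
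flat over $\Z$, of relative dimension $d$. Let $\Lb$ be an ample line bundle
with a hermitian metric of positive curvature, and put $\lh=\hat c_1(\Lb)$.
The \emph{arithmetic standard conjectures} for $(X,\Lb)$ say that, for
$2p\le d+1$,
\begin{equation}\label{HL}
\lh^{\,d+1-2p}:\CHh^p(X)_\R\longrightarrow\CHh^{d+1-p}(X)_\R
\quad\text{is bijective,}
\end{equation}
and that for nonzero $z\in\CHh^p(X)_\R$
\begin{equation}\label{HI}
\lh^{\,d+2-2p}z=0\quad\Longrightarrow\quad
(-1)^p\dg\big(z^2\,\lh^{\,d+1-2p}\big)>0 .
\end{equation}
They are expected to hold whenever $\Lb$ is arithmetically ample
\cite{Mo,KT}.

For arithmetic surfaces this is the theorem of Faltings and Hriljac
\cite{Fa,Hr}, and Moriwaki \cite{Mo} proved \eqref{HI} for $p=1$. Much less is
known in higher codimension. K\"unnemann \cite{Ku} reduced the conjectures to
the Arakelov Chow groups and proved them for projective space. On a variety
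with a cellular decomposition they hold once the metric is multiplied by a
sufficiently small constant \cite{KM,Tk}. In that regime the geometric
Hodge--Riemann relations dominate, and nothing follows for a metric given in
advance.

The closest earlier work is that of Kresch and Tamvakis \cite{KT}. They studied
the Grassmannian $G(r,N)$ with the natural metric on its Pl\"ucker bundle, and
they proved the conjectures for $r=2$. In that case each primitive cohomology
group has dimension at most one, and \eqref{HI} becomes an inequality
\begin{equation}\label{KTineq}
\sum_{n=1}^{N-1}\cH_n\big(1+(-1)^nR_n(s(s+1))\big)>0,\qquad
\cH_n=1+\frac12+\dots+\frac1n,
\end{equation}
for certain Racah polynomials $R_n$. They obtained \eqref{KTineq} from
estimates and conjectured the bound $|R_n|\le1$, which was later proved by
Caughman and Terada \cite{CT}. As far as we know, the case $3\le r\le N-3$ has
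remained open. The primitive groups are then large, and one has to show that a
matrix is positive. We shall see that bounding the individual Racah
polynomials by $1$ is not enough for this.

Our approach has a parallel in the paper of Geronimo and Iliev \cite{GI} on
multivariable Racah polynomials. They identify the eigenfunctions of an
operator by showing that it is triangular and self-adjoint. They then use a
duality between the degree and the variable to carry a property from the side
where it is visible to the side where it is hidden. In \cite{GI} the property
is a difference equation. Here it is positivity.

In Section~\ref{se2} we attach to $(X,\Lb)$ a self-adjoint operator $\Theta$
on primitive cohomology, whose positivity is equivalent to
\eqref{HL}--\eqref{HI}. In Section~\ref{se3} a triangular self-adjoint operator
lets us compute $\Theta$ for $G(r,N)$. The answer is a sum of Racah polynomials
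in $\binom r2$ noncommuting operators. In Section~\ref{se4} we pass to the dual
side, where each Racah polynomial becomes a multiple of an orthogonal
projection and $\Theta$ becomes a sum of squares. This proves the conjectures
for all Grassmannians with the Pl\"ucker metric (Theorem~\ref{thG}).
Section~\ref{se5} extends the sum of squares, and hence the conjectures, to all
compact Hermitian symmetric spaces (Theorem~\ref{thS}).

Section~\ref{se6} treats metrics with no symmetry. A convexity argument reduces
them to the invariant metric, where our formula applies. The conjectures follow
for every positive metric which gives $X$ at least its standard height
(Theorem~\ref{thM}). For products of projective spaces and quadrics they follow
for all arithmetically ample $\Lb$ (Corollary~\ref{coQ}). We do not prove the
latter statement for all Grassmannians. Remark~\ref{reopen} isolates a
finite-dimensional inequality which would imply it. Numerical values in low
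dimension are listed in the Appendix.

\section{The height operator}\label{se2}

Here we turn the conjectures into a question of linear algebra.

\subsection{Notation and known results}\label{ss2.1}

From now on $X=G/P$ is a flag scheme of a split semisimple group over $\Z$, of
relative dimension $d$. It has a cellular decomposition, so
$CH^p(X)_\R$ equals $H^p:=H^{2p}(X(\C),\R)$. We put $H=\bigoplus_pH^p$. Metrics
are smooth and invariant under complex conjugation. We call $\Lb$
\emph{positive} if $L$ is ample and $\om=c_1(\Lb)$ is a K\"ahler form. The
class of $\om$ is denoted by $\ell$.

We use the real arithmetic Chow groups of \cite{GS1,GS3}. Let $\curv(z)$ be the
curvature form of a class $z$, and let $a(\eta)$ be the class of the zero cycle
with Green form $\eta$. With $dd^c=\frac{i}{2\pi}\pd\pb$ we have
\begin{equation}\label{rules}
a(\eta)\,z=a(\eta\wedge\curv z),\qquad \curv a(\eta)=dd^c\eta,\qquad
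\dg a(\eta)=\frac12\int_{X(\C)}\eta .
\end{equation}
Multiplying the squared norm on $L$ by $e^{-\phi}$ adds $a(\phi)$ to $\lh$.

Let $\Lb$ be positive, and identify $H$ with the space of $\om$-harmonic forms.
The Arakelov Chow group $\Hh^p\subset\CHh^p(X)_\R$ consists of the classes with
harmonic curvature. Multiplication by $\lh$ preserves $\Hh=\bigoplus_p\Hh^p$,
and there is an exact sequence \cite{GS1,KM}
\begin{equation}\label{exact}
0\longrightarrow H^{p-1}\overset{a}{\longrightarrow}\Hh^p
\longrightarrow H^p\longrightarrow0 .
\end{equation}
By \eqref{rules}, the product of two elements of $a(H)$ is zero. A \emph{lift}
of $x\in H^p$ always means a preimage in $\Hh^p$.

We rely on the following theorem of K\"unnemann \cite{Ku}, which is also the
starting point of \cite{KT}: \emph{the statements \eqref{HL}--\eqref{HI} hold
for all $p$ if and only if they hold for all $p$ with $\Hh$ in place of
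$\CHh(X)_\R$.}

\subsection{The operator $\Theta$}\label{ss2.2}

For $0\le k\le d/2$ put $D=d-2k$, and let $P^k\subset H^k$ be the kernel of
$\ell^{D+1}$. By the Hodge--Riemann relations,
$$\langle x,y\rangle=(-1)^k\int xy\,\ell^{D}$$
is an inner product on $P^k$. The map $\ell^{D+2}:H^{k-1}\to H^{d-k+1}$ is
bijective. Hence each $x\in P^k$ has a unique lift $\hat x$ with
$\lh^{D+2}\hat x=0$, which we call \emph{distinguished}.

\begin{Definition}
The \emph{height operator} $\Theta=\Theta(\Lb)$ on $P^k$ is defined by
\begin{equation}\label{defTheta}
\lh^{D+1}\hat x=(D+1)\,a(\ell^D\Theta x).
\end{equation}
\end{Definition}

Multiplying \eqref{defTheta} by $\lh$ shows that $\Theta x\in P^k$. From
\eqref{rules} we get
\begin{equation}\label{form}
\langle\Theta x,y\rangle=\frac{2(-1)^k}{D+1}\,
\dg\big(\hat x\,\hat y\,\lh^{D+1}\big),
\end{equation}
so $\Theta$ is self-adjoint. Since $x$ and $y$ are primitive, \eqref{form}
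remains true for arbitrary lifts. On $P^0$ the operator $\Theta$ is the
normalized height
$$\tau(\Lb)=\frac{2\,\dg(\lh^{d+1})}{(d+1)\int\ell^d}.$$
Multiplying the squared norm by a constant $e^{-c}$ replaces $\Theta$ by
$\Theta+c$.

Reductions like the next one appear in \cite{KT} and \cite{Zh}.

\begin{Proposition}\label{prRed}
Let $\Lb$ be positive. The conjectures \eqref{HL}--\eqref{HI} hold for
$(X,\Lb)$ if and only if all eigenvalues of $\Theta$ on all the spaces $P^k$
are positive.
\end{Proposition}

\begin{proof}
The condition is necessary, by \eqref{HI} applied to distinguished lifts.
Suppose that it holds. For $x\in P^k$ put
$$x'=\lh\hat x-(D+1)\,a(\Theta x),\qquad\text{so that}\qquad\lh^Dx'=0 .$$
Let $x$ run through bases of the spaces $P^k$. By \eqref{exact} and the
Lefschetz decomposition, the elements $\lh^j\hat x$ and $a(\ell^j\Theta x)$
with $0\le j\le D$ form a basis of $\Hh$. Hence so do the elements
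$$\lh^j\hat x\quad(0\le j\le D+1),\qquad \lh^jx'\quad(0\le j\le D-1).$$
These are Jordan chains for $\lh$, and each is symmetric about the degree
$(d+1)/2$. This proves \eqref{HL} for $\Hh$.

Now let $2p\le d+1$ and $D=d-2p$. The kernel of $\lh^{D+2}$ in $\Hh^p$ consists
of the elements $z=\hat x+y'$ with $x\in P^p$ and $y\in P^{p-1}$, where
undefined spaces are read as zero. We have $\hat xy'\lh^{D+1}=0$, because
$\lh^{D+2}\hat x=0$ and $\ell^{D+1}x=0$. Moreover,
$$(y')^2\lh^{D+1}=\hat y^2\lh^{D+3}-2(D+3)\,a(\ell^{D+2}y\,\Theta y)
=-(D+3)\,a(\ell^{D+2}y\,\Theta y).$$
Therefore
$$(-1)^p\dg\big(z^2\lh^{D+1}\big)=\frac{D+1}2\langle\Theta x,x\rangle
+\frac{D+3}2\langle\Theta y,y\rangle ,$$
which is positive for $z\ne0$. K\"unnemann's theorem completes the proof.
\end{proof}

We shall compute $\Theta$ by means of the following lemma.

\begin{Lemma}\label{leB}
Let $x\mapsto\tilde x$ be a graded linear section of \eqref{exact}, and define
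an operator $B$ of degree zero on $H$ by
$$\lh\tilde x=\widetilde{\ell x}+a(Bx).$$
Suppose that $B=B_0+[\ell,C]$, where $B_0$ commutes with $\ell$ and $C$ has
degree $-1$. Then $\Theta=B_0$ on each $P^k$.
\end{Lemma}

\begin{proof}
For $x\in P^k$ we have $B_0x\in P^k$ and
$$\lh^{D+1}\tilde x=a\Big(\sum_{j=0}^D\ell^{D-j}B\ell^jx\Big)
=a\big((D+1)\ell^DB_0x+\ell^{D+1}Cx\big).$$
Thus $\tilde x-a(Cx)$ is the distinguished lift, and $\Theta x=B_0x$.
\end{proof}

From now on we extend $\Theta$ to $H$ by requiring that it commute with $\ell$.
This creates no new eigenvalues, and Lemma~\ref{leB} then reads $\Theta=B_0$.

For a finite-dimensional module over $\slt=\langle\se,\sh,\sff\rangle$, let
$Z\mapsto Z^\natural$ be the equivariant projection onto the invariants. It
commutes with all equivariant maps. If $Z$ has weight zero, then
$Z-Z^\natural$ is the image under $\se$ of a vector of weight $-2$. So if
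$\slt$ acts on $H$ with $\se=\ell$ and with $\sh=2p-d$ on $H^p$, then
\begin{equation}\label{natural}
\Theta=B^\natural .
\end{equation}

\section{Grassmannians and Racah polynomials}\label{se3}

Let $X=G(r,N)$ be the Grassmannian of rank $r$ quotients of $\Z^N$, so that
$d=r(N-r)$. The standard metric of $\C^N$ induces metrics on the tautological
sequence $0\to S\to\mathcal O^N\to Q\to0$. The \emph{Pl\"ucker metric} is that
of $\Lb_0=\det\overline Q$. The harmonic forms are exactly the
$U(N)$-invariant ones, so $\Hh$ is a ring. Our aim in this section is an
explicit formula for $\Theta(\Lb_0)$.

\subsection{The operator $\lh$ in terms of shifts}\label{ss3.1}

Arithmetic characteristic classes \cite{GS2} give a ring homomorphism
$g\mapsto\hat g=\hat g(\overline Q)$ from the symmetric polynomials in $r$
variables to $\Hh$. The image of $\hat g$ in $H$ is again written $g$. Let $p_n$
be the power sums and $h_n$ the complete symmetric polynomials, with $h_n=0$
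for $n<0$. Put $\cH_0=0$. Maillot and Tamvakis \cite{Ma,Ta} computed the
Bott--Chern forms of the tautological sequence, with the result
\begin{equation}\label{MT}
\hat p_{n+1}(\overline S)+\hat p_{n+1}(\overline Q)=(n+1)\,\cH_n\,a(p_n),
\qquad n\ge0 .
\end{equation}
Newton's identities and $a(H)^2=0$ turn \eqref{MT} into
$$\sum_j(-t)^j\hat c_j(\overline S)
=\Big(\sum_j\hat h_jt^j\Big)\Big(1-\sum_{n\ge1}\cH_n\,a(p_n)\,t^{n+1}\Big).$$
As $S$ has rank $N-r$, we deduce that
\begin{equation}\label{hrel}
\hat h_j=\sum_{n\ge1}\cH_n\,a(p_nh_{j-n-1})\qquad\text{for }j>N-r .
\end{equation}

For a vector $y$ of $r$ nonnegative integers, let
$$\sigma_y=\det(h_{y_i-r+j})_{i,j=1}^r=\det(t_j^{y_i})/\det(t_j^{r-i})$$
be the Schur polynomial. If $\varepsilon_1,\dots,\varepsilon_r$ are the unit
vectors, then $p_n\sigma_y=\sum_i\sigma_{y+n\varepsilon_i}$. In $H$ we have
$\sigma_y=0$ when some $y_i\ge N$, and the $\sigma_y$ with
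$N>y_1>\dots>y_r$ form a basis.

Let $V$ have the basis $v_0,\dots,v_{N-1}$, and identify $H$ with
$\bigwedge^rV\subset V^{\otimes r}$ by
$\sigma_y=v_{y_1}\wedge\dots\wedge v_{y_r}$. For $T\in\End V$, let $\rho(T)$ be
the sum of the actions of $T$ on the $r$ factors. The formulas
$$\se v_j=v_{j+1},\qquad \sff v_j=j(N-j)v_{j-1},\qquad \sh v_j=(2j+1-N)v_j,$$
with $v_N=0$, make $V$ an irreducible $\slt$-module. We fix an inner product
for which the $v_j$ are orthogonal and $\se^*=\sff$. Multiplication by $p_n$
on $H$ is $\rho(\se^n)$. In particular $\ell=\rho(\se)$, and $\rho(\sh)=2p-d$
on $H^p$.

We use the section $\sigma_y\mapsto\hat\sigma_y$, where all $y_i<N$. We have
$\lh\hat\sigma_y=\sum_i\hat\sigma_{y+\varepsilon_i}$. If $y_i=N-1$, then
\eqref{hrel} applies to the whole $i$-th row of the determinant
$\hat\sigma_{y+\varepsilon_i}$ and gives
$$\hat\sigma_{y+\varepsilon_i}
=\sum_{n=1}^{N-1}\cH_n\,a(p_n\sigma_{y-n\varepsilon_i}).$$
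Let $u_n\in\End V$ send $v_{N-1}$ to $v_{N-1-n}$ and the other basis vectors to
zero. The operator of Lemma~\ref{leB} is therefore
\begin{equation}\label{Bformula}
B=\sum_{n=1}^{N-1}\cH_n\,\rho(\se^n)\rho(u_n),
\qquad\text{where}\quad\tr(\se^nu_n)=1 .
\end{equation}

\subsection{A triangular self-adjoint operator}\label{ss3.2}

Put $\la(s)=s(s+1)$. The Casimir element
$\cas=\frac12(\se\sff+\sff\se)+\frac14\sh^2$ acts by $\la(s)$ on the
irreducible module of dimension $2s+1$. Give $\cE=\End V$ the inner product
$\tr(T_1^*T_2)$. The Clebsch--Gordan rule provides orthogonal decompositions
into irreducible modules
$$V\otimes V=\bigoplus_{s=0}^{N-1}U_s,\qquad \cE=\bigoplus_{n=0}^{N-1}Y_n,$$
with $\dim U_s=2s+1$ and $\dim Y_n=2n+1$. The operator $\se^n$ is a highest
weight vector of $Y_n$, and $Y_n^*=Y_n$.

Let $\cA_s$ be the algebra of invariants in $\cE\otimes\cE=\End(V\otimes V)$.
It consists of the polynomials in $\Omega=\cas|_{V\otimes V}$. We may view it
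as the algebra of functions of $s\in\{0,\dots,N-1\}$, and then its inner
product is $\sum_s(2s+1)F_1(s)F_2(s)$. The orthogonal polynomials in $\la(s)$
for this weight are the Racah polynomials \cite[\S1.2]{KS}
\begin{equation}\label{Racah}
R_n(\la(s))={}_4F_3\left[\begin{matrix}-n,\ n+1,\ -s,\ s+1\\
1,\ 1+N,\ 1-N\end{matrix}\,;1\right],\qquad 0\le n\le N-1 .
\end{equation}
They satisfy $R_n(0)=1$. Let $\cL$ be the operator on $\cE\otimes\cE$ given by
the action of $\cas$ on the first copy of the module $\cE$.

\begin{Lemma}\label{leTri}
The operator $\cL$ preserves $\cA_s$ and is self-adjoint. It is triangular: for
$n<N$, the element $\cL(\Omega^n)-\la(n)\Omega^n$ is a polynomial in $\Omega$
of degree less than $n$. Consequently, $R_n(\Omega)$ spans the invariants in
$Y_n\otimes\cE$.
\end{Lemma}

\begin{proof}
The operator $\cL$ is equivariant, and it acts by $\la(n)$ on the mutually
orthogonal spaces $Y_n\otimes\cE$. This gives the first statement. Each of
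these spaces contains exactly one line of invariants.

Up to an additive constant, $\Omega$ equals
$\se\otimes\sff+\sff\otimes\se+\frac12\sh\otimes\sh$. The products of at most
$n$ of the operators $\se,\sff,\sh$ span a submodule of $\cE$ with weights at
most $2n$, so they lie in $Y_0+\dots+Y_n$. Hence the linearly independent
elements $1,\Omega,\dots,\Omega^n$ span the sum of the first $n+1$ lines. This
proves triangularity. It also shows that the $n$-th line is spanned by a
polynomial of degree $n$ orthogonal to all polynomials of lower degree.
\end{proof}

\begin{Remark}
Comparing with the difference equation for \eqref{Racah}, we find that on
functions of $s$
$$-\cL=\frac{(s+1)(N^2-(s+1)^2)}{2(2s+1)}\,\triangle_s
-\frac{s(N^2-s^2)}{2(2s+1)}\,\nabla_s .$$
This is the operator $\cL_1$ of \cite{GI} for $\beta=(0,1,2)$, with $N-1$ in
place of $N$.
\end{Remark}

\subsection{The formula for $\Theta$}\label{ss3.3}

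Let $\Omega_{ij}$ denote $\Omega$ acting on the factors $i$ and $j$ of
$V^{\otimes r}$.

\begin{Theorem}\label{thF}
On $H=\bigwedge^rV$ we have
\begin{equation}\label{ThetaRacah}
\Theta(\Lb_0)=\frac1N\sum_{n=1}^{N-1}\cH_n
\Big(r+(-1)^n\sum_{i\ne j}R_n(\Omega_{ij})\Big).
\end{equation}
\end{Theorem}

\begin{proof}
By \eqref{natural} and \eqref{Bformula} we need the invariant part of
$$\rho(\se^n)\rho(u_n)=\rho(\se^nu_n)+\sum_{i\ne j}(\se^n\otimes u_n)_{ij}.$$
Schur's lemma gives $(\se^nu_n)^\natural=1/N$. Lemma~\ref{leTri} gives
$(\se^n\otimes u_n)^\natural=c\,R_n(\Omega)$ for some constant $c$.

To find $c$, take a unit vector $\zeta\in U_0$. The functional
$Z\mapsto(\zeta,Z\zeta)$ is invariant, so it takes the value $c$ at
$\se^n\otimes u_n$, and the value $\tr(T)/N$ at $1\otimes T$. Since
$(\se\otimes1)\zeta=-(1\otimes\se)\zeta$, we have
$(\se^n\otimes u_n)\zeta=(-1)^n(1\otimes u_n\se^n)\zeta$. Thus
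\begin{equation}\label{twobody}
(\se^n\otimes u_n)^\natural=\frac{(-1)^n}N\,R_n(\Omega),
\end{equation}
and \eqref{ThetaRacah} follows.
\end{proof}

For $r=2$, the positivity of \eqref{ThetaRacah} is the inequality
\eqref{KTineq}, with $s\equiv N\pmod 2$. For $r\ge3$ the operators
$\Omega_{ij}$ do not commute, and $|R_n|\le1$ bounds each bracket from below
only by the negative number $r(2-r)$.

\section{Positivity}\label{se4}

We now show that each bracket in \eqref{ThetaRacah} is nevertheless a
nonnegative operator.

\subsection{Duality}\label{ss4.1}

Let $\cA_n$ be the algebra of equivariant operators on $\cE$. It is spanned by
the orthogonal projections $\pi_n$ onto the $Y_n$, so it is the algebra of
functions of the degree $n$. Define an equivariant linear isomorphism
$$\bi:\cE\otimes\cE\to\End\cE,\qquad \bi(T_1\otimes T_2)(Z)=\tr(T_2Z)\,T_1 .$$
It maps $\cA_s$ onto $\cA_n$, and it turns the difference operator $\cL$ into
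multiplication by $\la(n)$. Fix an orthonormal basis $\{T_{n,\alpha}\}$ of
each $Y_n$.

\begin{Lemma}\label{leDual}
For $T_1\in Y_n$ and $T_2\in\cE$ we have
\begin{equation}\label{proj}
(T_1\otimes T_2)^\natural=\frac{\tr(T_1T_2)}{2n+1}
\sum_\alpha T_{n,\alpha}^*\otimes T_{n,\alpha}.
\end{equation}
In particular,
\begin{equation}\label{dual}
(-1)^n\,\frac{2n+1}N\,R_n(\Omega)=\bi^{-1}(\pi_n)
=\sum_\alpha T_{n,\alpha}^*\otimes T_{n,\alpha}.
\end{equation}
\end{Lemma}

\begin{proof}
The $T_{n,\alpha}^*$ also form an orthonormal basis of $Y_n$, which gives the
second equality in \eqref{dual}. The operator $\bi(T_1\otimes T_2)$ has image
in $Y_n$ and trace $\tr(T_1T_2)$. Both properties pass to its invariant part,
which is therefore $\tr(T_1T_2)\,\pi_n/(2n+1)$. This is \eqref{proj}. Comparing
it with \eqref{twobody} yields the first equality in \eqref{dual}.
\end{proof}

Since $V$ is self-dual, the modules $V\otimes V$ and $\cE$ can be interchanged.
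This is the source of the symmetry $R_n(\la(s))=R_s(\la(n))$, a one-variable
instance of the duality in \cite{GI}. In the language of tensor operators and
$6j$-symbols, \eqref{dual} goes back to Racah \cite{Ra}.

\subsection{The conjectures for Grassmannians}\label{ss4.2}

Define nonnegative operators on $\bigwedge^rV$ by
$$C_n=\sum_\alpha\rho(T_{n,\alpha})^*\rho(T_{n,\alpha}).$$

\begin{Theorem}\label{thG}
For all $0<r<N$, the height operator of $G(r,N)$ with the Pl\"ucker metric
satisfies
\begin{equation}\label{SOS}
\Theta(\Lb_0)=\sum_{n=1}^{N-1}\frac{\cH_n}{2n+1}\,C_n
\ \ge\ \frac{r(N-r)(N+1)}{N(2N-1)}\,\cH_{N-1}>0 .
\end{equation}
Hence \eqref{HL} and \eqref{HI} hold for $(G(r,N),\Lb_0)$ in every
codimension.
\end{Theorem}

\begin{proof}
By Schur's lemma $\sum_\alpha T_{n,\alpha}^*T_{n,\alpha}=(2n+1)/N$. Together
with \eqref{dual} this gives
$$C_n=\frac{2n+1}N\Big(r+(-1)^n\sum_{i\ne j}R_n(\Omega_{ij})\Big),$$
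so the equality in \eqref{SOS} is Theorem~\ref{thF}.

The sum of all $T_{n,\alpha}^*\otimes T_{n,\alpha}$, including $n=0$, is the
transposition of the two factors. It acts by $-1$ on antisymmetric tensors, so
$\sum_{n\ge0}C_n=rN-r(r-1)$. As $C_0=r^2/N$, we get
$\sum_{n\ge1}C_n=r(N-r)(N+1)/N$. The sequence $\cH_n/(2n+1)$ decreases for
$n\ge1$, because $(2n+1)/(n+1)<2\cH_n$. This proves the inequality, and
Proposition~\ref{prRed} applies.
\end{proof}

\section{Other Hermitian symmetric spaces}\label{se5}

The sum of squares \eqref{SOS} makes sense for other root systems, and we show
here that it remains correct.

Let $G$ be a simple simply connected Chevalley group over $\Z$. Let $\ft$ be
the real span of the cocharacters of its split maximal torus, $W$ the Weyl
group, and $K\subset G(\C)$ the standard compact form. Let $\mu\in\ft$ be a
minuscule fundamental coweight, so that the roots take only the values
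$0,\pm1$ on $\mu$. Let $P$ be the parabolic subgroup whose roots are
nonpositive on $\mu$, and let $M$ be its Levi subgroup. We call $X=G/P$ an
\emph{irreducible Hermitian symmetric space}. These are the Grassmannians, the
quadrics of dimension at least $3$, the Lagrangian Grassmannians, the spinor
varieties, and two spaces of types $E_6$ and $E_7$.

Normalize the $W$-invariant inner product on $\ft$ so that
$\varpi=(\mu,\cdot)$ is a fundamental weight. It defines the ample generator
$L$ of the Picard group. The \emph{standard metric} $\Lb_0$ is the
$K$-invariant metric for which an integral generator of the fibre over the base
point has norm one. Again the harmonic forms are the invariant ones, and $\Hh$
is a ring.

\subsection{The arithmetic relations}\label{ss5.1}

Put $\mathcal S=\R[\ft]^{W_M}$. By Borel's theorem, $H$ is the quotient of
$\mathcal S$ by the ideal generated by the $W$-invariants of positive degree.
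The directional derivative $\pd_\mu$ preserves $\mathcal S$.

\begin{Proposition}\label{prPhi}
The map $\mathcal S\to H$ lifts to a graded ring homomorphism
$\Phi:\mathcal S\to\Hh$ such that $\Phi(\varpi)=\lh$ and
\begin{equation}\label{genrel}
\Phi(g)=\cH_n\,a(\pd_\mu g)
\end{equation}
for every $W$-invariant $g$ which is homogeneous of degree $n+1$.
\end{Proposition}

\begin{proof}
Let $U$ be a lattice with an action of $M$, with weight lattices $U_\nu$ and
character $\chi_U$. A real metric on $U$ invariant under $K\cap M(\C)$ makes
$G\times^PU$ a hermitian bundle $\overline E_U$. Put
$$\Phi'(U)=\chh(\overline E_U)
-a\Big(2\sum_\nu\dg(\overline U_\nu)\,e^\nu\Big)\in\Hh .$$
Recall from \cite{GS2} that for a family of metrics $h_t$ on a bundle $E$,
with curvatures $F_t$ normalized by the factor $i/2\pi$,
\begin{equation}\label{anomaly}
\frac d{dt}\chh(E,h_t)=-a\big(\tr(h_t^{-1}\dot h_t\,e^{F_t})\big).
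\end{equation}
Two invariant metrics on $U$ differ by a positive operator $\gamma$ commuting
with $M$. By \eqref{anomaly}, changing the metric adds
$-a(\sum_\nu\log\det(\gamma|_{U_\nu})e^\nu)$ to each of the two terms whose
difference is $\Phi'(U)$. So $\Phi'(U)$ does not depend on the metric.

An exact sequence of $M$-lattices, with the induced metrics, gives a sequence
of bundles that splits orthogonally and holomorphically over $\C$. Hence
$\Phi'$ is additive. It is multiplicative because $\chh$ is, and because
$a(H)^2=0$. By Serre's theorem \cite{Se}, the character identifies the
Grothendieck ring of $M$-lattices with the representation ring of $M(\C)$. Thus
$\Phi'$ is a ring homomorphism on characters. It kills a power of the
augmentation ideal, so it extends to the completion $\R[[\ft]]^{W_M}$. Also
$\Phi'(e^\varpi)=e^{\lh}$, and therefore $\Phi'(\varpi)=\lh$.

Now let $U$ be a $G$-lattice with a $K$-invariant metric $h$. The constant
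bundle $E=X\times U$ is filtered by the eigenvalues of $\mu$, the lowest ones
giving subbundles, and its graded bundle is $E_U$. The trivial connection is
$\nabla+A-A^*$, where $\nabla$ is the Chern connection of $E_U$ and $A$ is a
$(0,1)$-form. Since $\mu$ is minuscule, $A$ lowers the eigenvalue of $\mu$ by
exactly one.

For $0<t\le1$ put $h_t=h(t^{-\mu}\cdot,\cdot)$. The Chern connection of
$(E,h_t)$ is $\nabla+A-tA^*$. At $t=1$ it is flat, and the components of its
curvature vanish separately in each $\mu$-degree. It follows that
$F_t=(1-t)F$, where $F$ is the normalized curvature of $\nabla$.

Let $b(t)=\chh(E_U,h_t)-\chh(E,h_t)$. Up to sign, this is the Bott--Chern class
of the filtration. In $h_t$-unitary frames the connection is
$\nabla+\sqrt t\,(A-A^*)$. So the second fundamental forms tend to zero in
$C^\infty$ as $t\to0$, and the explicit formula of Bott and Chern
\cite[\S4]{BC} shows that $b(t)\to0$. By \eqref{anomaly},
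\begin{equation}\label{b1}
b(1)=\int_0^1a\big(\tr\mu\,(e^F-e^{(1-t)F})\big)\frac{dt}t
=\sum_{n\ge1}\cH_n\,a\Big(\frac{\tr\mu F^n}{n!}\Big).
\end{equation}
The form $\tr\mu e^F$ represents $\pd_\mu\chi_U$.

The series $\sum_\nu\dg(\overline U_\nu)e^\nu$ is $W$-invariant, because $W$
has representatives in $G(\Z)\cap K$. Its image in $H$ is therefore the constant
$\dg\overline U$. Since $\chh(E,h)=\chi_U(0)+a(2\dg\overline U)$, we obtain
$\Phi'(\chi_U)=\chi_U(0)+b(1)$. The characters of $G$ span a dense subspace of
$\R[[\ft]]^W$, so \eqref{b1} proves \eqref{genrel} for $\Phi'$.

Finally, for $g\in\mathcal S$ homogeneous of degree $j$, let $\Phi(g)$ be the
component of $\Phi'(g)$ in $\Hh^j$. The other components lie in the square-zero
ideal $a(H)$. Hence $\Phi$ is still multiplicative, and it has all the required
properties.
\end{proof}

\subsection{The dual Lie algebra}\label{ss5.2}

Let $\gd$ be the split real Lie algebra with the dual root system. We identify
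its Cartan subalgebra with $\ft$ by the inner product, and we extend the latter
to an invariant form on $\gd$. Let $\rho$ be the minuscule representation
$V_\mu$ of $\gd$. Its weights are the elements of $W\mu$, each with
multiplicity one.

Let $*$ be the Chevalley anti-involution. Then $(Z_1^*,Z_2)$ is an inner
product on $\gd$, and $V_\mu$ has an inner product with
$\rho(Z^*)=\rho(Z)^*$. Choose a principal $\slt$-triple with $\sh\in\ft$
dominant and $\se^*=\sff$. Decompose $\gd=\bigoplus_iY_i$ orthogonally into
irreducible $\slt$-modules of dimensions $2n_i+1$. The $n_i\ge1$ are the
exponents of $G$. Each $Y_i$ is generated by a vector in $\ft$, so
$Y_i^*=Y_i$. Let $e_i\in Y_i$ be a highest weight vector of norm one. For an
orthonormal basis $\{T_{i,\alpha}\}$ of $Y_i$ put
$$C_i=\sum_\alpha\rho(T_{i,\alpha})^*\rho(T_{i,\alpha}).$$

By Kostant's theorem \cite{Ko}, the ring of invariant polynomials on $\gd$,
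which is $\R[\ft]^W$, restricts isomorphically onto the ring of polynomial
functions on the slice
$$\kappa(c)=\se+\sum_ic_ie_i^* .$$
We regard $c_i$ as an invariant polynomial. It is homogeneous of degree
$n_i+1$. Its gradient at $\se$ commutes with $\se$ and has pairing
$\delta_{ij}$ with $e_j^*$, so this gradient equals $e_i$.

The next lemma is a known form of the equivariant Satake isomorphism
\cite{Gi,Pa}. We include the short proof. The space $V_\mu$ is graded by
$(\rho(\sh)+d)/2$, so that a lowest weight vector $v_-$ has degree zero.

\begin{Lemma}\label{leSat}
There is an isomorphism of graded $\R[c]$-modules $\mathcal S\cong V_\mu[c]$
under which multiplication by $\pd_\mu g$ becomes $\rho(\nabla g(\kappa(c)))$
for each $g\in\R[\ft]^W$.
\end{Lemma}

\begin{proof}
We use Broer's theorem \cite{Br}. Let $\mathcal U$ be a module over the adjoint
group in which twice a root is never a weight. Then restriction is a bijection
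from the equivariant polynomial maps $\gd\to\mathcal U$ to the $W$-equivariant
polynomial maps from $\ft$ to the zero weight space of $\mathcal U$.

This applies to $\mathcal U=\End V_\mu$, whose zero weight space consists of
the diagonal matrices. Taking the diagonal entry at $\mu$, we identify the
algebra of equivariant maps $\gd\to\End V_\mu$ with $\mathcal S$. The map
$\rho(\nabla g)$ corresponds to $\pd_\mu g$. Evaluation at $\kappa(c)$ now makes
$V_\mu[c]$ a graded $\mathcal S$-module.

Consider the map $\mathcal S\to V_\mu[c]$ given by $x\mapsto xv_-$. Modulo the
$c_i$ it becomes a map of $H$-modules $H\to V_\mu$, where $\ell$ acts by
$\rho(\se)$. Every nonzero ideal of $H$ contains $\ell^d$, and
$\rho(\se)^dv_-\ne0$. So the reduced map is injective. Both $\R[c]$-modules are
graded and free of rank $|W/W_M|$, and Nakayama's lemma finishes the proof.
\end{proof}

By a \emph{Hermitian symmetric space} we mean a finite product
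$X=\prod_jX_j$ of irreducible ones. An ample bundle on $X$ is an exterior
product of powers $L_j^{m_j}$ with $m_j\ge1$. Its standard metric $\Lb_0$ is the
product of the standard metrics.

\begin{Theorem}\label{thS}
For an irreducible Hermitian symmetric space we have, on $H\cong V_\mu$,
\begin{equation}\label{SOS2}
\Theta(\Lb_0)=\sum_i\frac{\cH_{n_i}}{2n_i+1}\,C_i>0 .
\end{equation}
For a product, $\Theta(\Lb_0)=\sum_jm_j\Theta_j$, where $\Theta_j$ is the
operator \eqref{SOS2} acting on the $j$-th factor of $H$. Hence \eqref{HL} and
\eqref{HI} hold for every ample bundle, with its standard metric, on every
Hermitian symmetric space.
\end{Theorem}

\begin{proof}
Restrict $\Phi$ to $V_\mu\subset V_\mu[c]\cong\mathcal S$. This is a graded
section of \eqref{exact}. Since $\varpi=\pd_\mu\frac12(t,t)$ acts by
$\rho(\kappa(c))$, we get for $v\in V_\mu$
\begin{align*}
\lh\,\Phi(v)&=\Phi(\rho(\se)v)+\sum_i\Phi(c_i)\,\Phi(\rho(e_i^*)v)\\
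&=\Phi(\rho(\se)v)+a\Big(\sum_i\cH_{n_i}\,\rho(e_i)\rho(e_i^*)v\Big).
\end{align*}
The second line uses \eqref{genrel} and the fact that $\pd_\mu c_i$ acts on $H$
by $\rho(e_i)$. The proof of \eqref{proj}, with the invariant form in place of
the trace form, gives
$$(e_i\otimes e_i^*)^\natural=\frac1{2n_i+1}\sum_\alpha
T_{i,\alpha}^*\otimes T_{i,\alpha}.$$
So the formula in \eqref{SOS2} follows from \eqref{natural}. The $C_i$ are
nonnegative, and their sum is the Casimir operator of $\gd$, a positive scalar.
This proves positivity.

For a product we use the exterior product of the sections. Then
$B=\sum_jm_jB_j$ and $\ell=\sum_jm_j\ell_j$. If $B_j=\Theta_j+[\ell_j,C^{(j)}]$,
then $B=\sum_jm_j\Theta_j+[\ell,\sum_jC^{(j)}]$, and Lemma~\ref{leB} applies.
\end{proof}

\section{Arbitrary metrics}\label{se6}

The spaces $P^k$ and their inner products do not depend on the metric of $L$.
We can therefore compare the height operators of different metrics. The model
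for the argument is the proof by Donaldson and Chen that a critical point of a
geodesically convex functional on K\"ahler potentials is a minimum \cite{Ch}.

\subsection{Convexity}\label{ss6.1}

Let $\Lb_t$ be a smooth path of positive metrics on $L$, with
$\lh_t=\lh_0+a(\phi_t)$ and $\om_t=\om_0+dd^c\phi_t$. If locally
$\om_t=\frac i{2\pi}\sum g_{j\bar l}\,dz_j\wedge d\bar z_l$, we put
$|\pd u|^2=\sum g^{j\bar l}u_ju_{\bar l}$ for a real function $u$.

Fix $x\in P^k$ with $\langle x,x\rangle=1$, and let $\xi_t$ be its
$\om_t$-harmonic representative. The form $\xi_t\,\om_t^{D+1}$ is harmonic and
exact, hence zero. So $\xi_t$ is primitive at each point, and by the pointwise
Hodge--Riemann relations
$$m_t=(-1)^k\xi_t^2\,\om_t^D$$
is a probability measure.

\begin{Proposition}\label{prConv}
The function $E_x(t)=\langle\Theta(\Lb_t)x,x\rangle$ satisfies
$$\dot E_x=\int\dot\phi\,m_t,\qquad
\ddot E_x\ge\int\big(\ddot\phi-|\pd\dot\phi|^2\big)\,m_t ,$$
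with equality when $k=0$.
\end{Proposition}

\begin{proof}
We omit the subscript $t$ and put $u=\dot\phi$. Differentiate \eqref{form},
using a smooth family of lifts of $x$. The variation of the lift contributes
nothing, because $\xi\om^{D+1}=0$. The variation of $\lh$ gives the first
formula. Differentiating again, we get
\begin{equation}\label{second}
\ddot E_x=\int\ddot\phi\,m+2I+J,
\end{equation}
where
$$I=(-1)^k\int u\,\xi\,\dot\xi\,\om^D,\qquad
J=(-1)^kD\int u\,dd^cu\,\xi^2\om^{D-1}.$$
The derivative of $\xi\om^{D+1}=0$ is
\begin{equation}\label{constraint}
\dot\xi\,\om^{D+1}=-(D+1)\,dd^cu\,\xi\,\om^D .
\end{equation}
Hence $\dot\xi\,\om^{D+2}=0$. Equivalently $\Lambda^2\dot\xi=0$, where
$\Lambda$ is the adjoint of multiplication by $\om$.

We construct two primitive forms of type $(k-1,k)$. The K\"ahler identity
$[\Lambda,\pb]=-i\pd^*$ gives $\pb\Lambda\dot\xi=i\pd^*\dot\xi$. Since $\dot\xi$
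is exact, the real form $\eta=-2\pi\,\Box^{-1}\Lambda\dot\xi$ satisfies
$dd^c\eta=\dot\xi$. Here $\Box^{-1}$ is the Green operator of the
$\pd$-Laplacian. The form $\Lambda\pb\Lambda\dot\xi$ equals
$i\pd^*\Lambda\dot\xi$, because $\Lambda$ commutes with $\pd^*$. It also equals
$-i\pd^*\Lambda\dot\xi$, because $\Lambda^2\dot\xi=0$. So it vanishes, and
$\alpha=\pb\eta$ is primitive.

Next, let $v$ be the $(1,0)$ vector field with $\iota_v\om=\pb u$. The form
$\beta=\iota_v\xi$ is primitive, since $\iota_v$ commutes with $\Lambda$.
Contracting $\xi\om^{D+1}=0$ with $v$ gives
\begin{equation}\label{beta}
\beta\,\om^{D+1}=-(D+1)\,\pb u\,\xi\,\om^D .
\end{equation}
Contracting the zero form $\pb u\,\xi^2\om^D$ with $\bar v$ gives
\begin{equation}\label{betabar}
2\,\pb u\,\bar\beta\,\xi\,\om^D=\bar v(u)\,\xi^2\om^D
-D\,\pb u\,\pd u\,\xi^2\om^{D-1},
\end{equation}
and $\frac i{2\pi}\bar v(u)=-|\pd u|^2$.

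The hermitian form
$$[\gamma_1,\gamma_2]=\frac{(-1)^k}{D+1}\cdot\frac i{2\pi}
\int\gamma_1\,\bar\gamma_2\,\om^{D+1}$$
is positive on primitive forms of type $(k-1,k)$. For even forms
$\eta_1,\eta_2$ and a closed form $\Xi$ of pure type, Stokes' formula gives
$\frac i{2\pi}\int\pb\eta_1\,\pd\eta_2\,\Xi=\int\eta_1\,dd^c\eta_2\,\Xi$, and
this expression is symmetric in $\eta_1,\eta_2$. Combining it with
\eqref{constraint}, \eqref{beta} and \eqref{betabar}, we find
$$[\alpha,\alpha]=-I,\qquad[\beta,\alpha]=-I,\qquad
2[\beta,\beta]=\int|\pd u|^2m+J .$$
Thus \eqref{second} becomes
$$\ddot E_x=\int\big(\ddot\phi-|\pd u|^2\big)\,m
+2[\alpha-\beta,\alpha-\beta].$$
The last term is nonnegative, and it vanishes if $k=0$.
\end{proof}

\begin{Theorem}\label{thMin}
Let $\Lb_0$ and $\Lb$ be positive metrics on the same line bundle over a flag
scheme, and suppose that $\Lb_0$ is invariant under the compact form $K$. Then
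on each $P^k$
$$\Theta(\Lb)-\tau(\Lb)\ \ge\ \Theta(\Lb_0)-\tau(\Lb_0).$$
\end{Theorem}

\begin{proof}
Chen \cite{Ch} proved that for each $\epsilon>0$, any two K\"ahler potentials
are joined by a unique smooth path $\phi_t$, $0\le t\le1$, of K\"ahler
potentials with
$$\big(\ddot\phi-|\pd\dot\phi|^2\big)\,\om_t^d=\epsilon\,\om_0^d .$$
Take such a path from $\Lb_0$ to $\Lb$. By uniqueness it is invariant under
complex conjugation. For a unit vector $x\in P^k$ put
$f(t)=E_x(t)-\tau(\Lb_t)$. By Proposition~\ref{prConv}, $\ddot E_x\ge0$, while
$\tau(\Lb_t)$ has second derivative $\epsilon$. Hence $\ddot f\ge-\epsilon$.

At $t=0$ the harmonic forms are $K$-invariant. So $m_0$ is the invariant
probability measure on $X(\C)$, whatever $x$ and $k$ are. This gives
$\dot f(0)=0$, and therefore $f(1)\ge f(0)-\epsilon/2$. Now let
$\epsilon\to0$.
\end{proof}

\subsection{The height threshold}\label{ss6.2}

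Let $L$ be ample on a Hermitian symmetric space $X$, with standard metric
$\Lb_0$. Let $\theta$ be the least eigenvalue of the explicit operator in
Theorem~\ref{thS}, and put
$$\delta(X,L)=\tau(\Lb_0)-\theta .$$
The number $\tau(\Lb_0)$ is itself an eigenvalue, and $\theta>0$. Thus
$0\le\delta(X,L)<\tau(\Lb_0)$. We can now state our result in its general
form.

\begin{Theorem}\label{thM}
Let $\Lb$ be a positive line bundle on a Hermitian symmetric space $X$ over
$\Z$. If $\tau(\Lb)>\delta(X,L)$, then \eqref{HL} and \eqref{HI} hold for
$(X,\Lb)$ in every codimension. In particular, they hold in each of the
following cases:
\begin{itemize}
\item[(i)] $\dg\hat c_1(\Lb)^{d+1}\ge\dg\hat c_1(\Lb_0)^{d+1}$;
\item[(ii)] $\Lb$ is arithmetically ample and its metric is $K$-invariant.
\end{itemize}
The threshold is sharp: the conjectures fail for some positive $\Lb$ with
$\tau(\Lb)=\delta(X,L)$.
\end{Theorem}

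\begin{proof}
By Theorem~\ref{thMin}, $\Theta(\Lb)\ge\tau(\Lb)-\delta(X,L)$, so
Proposition~\ref{prRed} applies. Case (i) follows from
$\delta(X,L)<\tau(\Lb_0)$. In case (ii) the squared norm is $e^{-c}$ times the
standard one. The base point then has height $c/2$, so $c\ge0$ and we are in
case (i). Finally, the choice $c=-\theta$ gives $\tau(\Lb)=\delta(X,L)$ and
makes $\Theta(\Lb)$ singular.
\end{proof}

\begin{Corollary}\label{coQ}
Let $X$ be a product of projective spaces and smooth split quadrics over $\Z$,
and let $\Lb$ be positive. Then \eqref{HL} and \eqref{HI} hold for all $p$ if
and only if $\dg\hat c_1(\Lb)^{d+1}>0$. In particular, they hold for every
arithmetically ample $\Lb$.
\end{Corollary}

\begin{proof}
The condition is \eqref{HI} for $p=0$, so it is necessary. For sufficiency we
show that $\delta(X,L)=0$. By the product formula in Theorem~\ref{thS} we may
assume that $X$ is irreducible. For projective spaces and odd-dimensional
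quadrics, $P^k=0$ for $k>0$, and there is nothing to prove.

Let $X$ be a quadric of dimension $2q$ with $q\ge2$. Then
$\gd=\mathfrak{so}_{2q+2}$, with half the trace form of the vector
representation $V_\mu$. Under the principal $\slt$ we have
$V_\mu=V'\oplus P^q$, where $V'$ is irreducible of dimension $2q+1$. Likewise
$\gd=\mathfrak{so}(V')\oplus V'$. The first summand has the exponents
$1,3,\dots,2q-1$, and the second has the exponent $q$.

Each $C_i$ has trace $2(2n_i+1)$. Those from the first summand vanish on $P^q$.
The one from the second summand has equal traces on $V'$ and on $P^q$. By
\eqref{SOS2},
$$\Theta|_{P^q}=\cH_q,\qquad
\tau(\Lb_0)=\frac1{2q+1}\Big(\cH_q+2\sum_{j=1}^q\cH_{2j-1}\Big).$$
The sequence $\cH_n$ is concave, and the mean of $1,3,\dots,2q-1$ is $q$. Hence
$\tau(\Lb_0)\le\cH_q$, as required.
\end{proof}

\begin{Remark}\label{reopen}
The conclusion of Corollary~\ref{coQ} holds for $G(r,N)$ exactly when the
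operator \eqref{ThetaRacah} attains its least eigenvalue on $P^0$. The table in
the Appendix shows that this is so for $N\le6$. We do not know whether it is
true for all $N$.
\end{Remark}

\appendix
\section{Explicit values in low dimension}

The following eigenvalues of $\Theta(\Lb_0)$ come from \eqref{ThetaRacah}, and
from \eqref{SOS2} for the Lagrangian Grassmannian $LG(3,6)$. All nonzero
primitive spaces in the table are lines, and a dash means that $P^k=0$.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
X&P^0&P^2&P^3&P^4\\ \hline
G(2,4)&43/30&3/2&-&-\\
G(2,5)&799/420&89/45&-&-\\
G(2,6)&1441/630&149/63&-&43/18\\
G(3,6)&269/105&119/45&75/28&-\\
LG(3,6)&1063/420&-&11/4&-
\end{array}$$
For example, for $G(2,4)$ the space $P^0$ corresponds to $s=2$, where
$R_1,R_2,R_3$ take the values $\frac15,-\frac35,\frac15$. This gives
$$\tau(\Lb_0)=\frac12\Big(\frac45+\frac32\cdot\frac25
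+\frac{11}6\cdot\frac45\Big)=\frac{43}{30}.$$
The first column provides a check on the normalizations. It gives
$\dg\lh^5=43/6$ for $G(2,4)$ and $\dg\lh^7=2126/15$ for $LG(3,6)$, in agreement
with the height formula of Kaiser and K\"ohler \cite{KK}.

\begin{thebibliography}{99}

\bibitem{BC} R.~Bott and S.~S.~Chern, \emph{Hermitian vector bundles and the
equidistribution of the zeroes of their holomorphic sections}, Acta Math. 114
(1965), 71--112.

\bibitem{Br} A.~Broer, \emph{The sum of generalized exponents and Chevalley's
restriction theorem for modules of covariants}, Indag. Math. 6 (1995),
385--396.

\bibitem{CT} J.~S.~Caughman and T.~S.~Terada, \emph{Proof of the
Kresch--Tamvakis conjecture}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem{Ch} X.~X.~Chen, \emph{The space of K\"ahler metrics}, J. Differential
Geom. 56 (2000), 189--234.

\bibitem{Fa} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math.
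119 (1984), 387--424.

\bibitem{GI} J.~S.~Geronimo and P.~Iliev, \emph{Bispectrality of multivariable
Racah--Wilson polynomials}, Constr. Approx. 31 (2010), 417--457.

\bibitem{GS1} H.~Gillet and C.~Soul\'e, \emph{Arithmetic intersection theory},
Publ. Math. IH\'ES 72 (1990), 93--174.

\bibitem{GS2} H.~Gillet and C.~Soul\'e, \emph{Characteristic classes for
algebraic vector bundles with Hermitian metric, I, II}, Ann. of Math. 131
(1990), 163--203, 205--238.

\bibitem{GS3} H.~Gillet and C.~Soul\'e, \emph{Arithmetic analogs of the
standard conjectures}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer.
Math. Soc., 1994, 129--140.

\bibitem{Gi} V.~Ginzburg, \emph{Perverse sheaves on a loop group and Langlands'
duality}, arXiv:alg-geom/9511007.

\bibitem{Hr} P.~Hriljac, \emph{Heights and Arakelov's intersection theory},
Amer. J. Math. 107 (1985), 23--38.

\bibitem{KK} C.~Kaiser and K.~K\"ohler, \emph{A fixed point formula of
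Lefschetz type in Arakelov geometry III: representations of Chevalley schemes
and heights of flag varieties}, Invent. Math. 147 (2002), 633--669.

\bibitem{KS} R.~Koekoek and R.~F.~Swarttouw, \emph{The Askey-scheme of
hypergeometric orthogonal polynomials and its $q$-analogue}, Report 98-17,
Delft University of Technology, 1998.

\bibitem{Ko} B.~Kostant, \emph{Lie group representations on polynomial rings},
Amer. J. Math. 85 (1963), 327--404.

\bibitem{KT} A.~Kresch and H.~Tamvakis, \emph{Standard conjectures for the
arithmetic Grassmannian $G(2,N)$ and Racah polynomials}, Duke Math. J. 110
(2001), 359--376.

\bibitem{Ku} K.~K\"unnemann, \emph{Some remarks on the arithmetic Hodge index
conjecture}, Compositio Math. 99 (1995), 109--128.

\bibitem{KM} K.~K\"unnemann and V.~Maillot, \emph{Th\'eor\`emes de Lefschetz et
de Hodge arithm\'etiques pour les vari\'et\'es admettant une d\'ecomposition
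cellulaire}, in: Regulators in analysis, geometry and number theory, Progr.
Math. 171, Birkh\"auser, 2000, 197--205.

\bibitem{Ma} V.~Maillot, \emph{Un calcul de Schubert arithm\'etique}, Duke
Math. J. 80 (1995), 195--221.

\bibitem{Mo} A.~Moriwaki, \emph{Hodge index theorem for arithmetic cycles of
codimension one}, Math. Res. Lett. 3 (1996), 173--183.

\bibitem{Pa} D.~I.~Panyushev, \emph{Weight multiplicity free representations,
$\mathfrak g$-endomorphism algebras, and Dynkin polynomials}, J. London Math.
Soc. 69 (2004), 273--290.

\bibitem{Ra} G.~Racah, \emph{Theory of complex spectra II}, Phys. Rev. 62
(1942), 438--462.

\bibitem{Se} J.-P.~Serre, \emph{Groupes de Grothendieck des sch\'emas en
groupes r\'eductifs d\'eploy\'es}, Publ. Math. IH\'ES 34 (1968), 37--52.

\bibitem{Tk} Y.~Takeda, \emph{A relation between standard conjectures and their
arithmetic analogues}, Kodai Math. J. 21 (1998), 249--258.

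\bibitem{Ta} H.~Tamvakis, \emph{Bott--Chern forms and arithmetic
intersections}, Enseign. Math. 43 (1997), 33--54.

\bibitem{Zh} S.-W.~Zhang, \emph{Standard conjectures and height pairings}, Pure
Appl. Math. Q. 18 (2022).

\end{thebibliography}

\end{document}
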